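\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tT}{\widetilde{\Theta}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\CONN}{\mathrm{CONN}}
\newcommand{\COMP}{\mathrm{COMP}}
\newcommand{\TREE}{\mathrm{TREE}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\DISJ}{\mathrm{DISJ}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\QIC}{\mathrm{QIC}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Tight Topology Dependent Bounds on Quantum Speedups\\ for Spanning Trees and Connectivity}
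\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum communication is known not to speed up minimum spanning tree or connectivity in the CONGEST model on the worst-case network. We ask what happens on all the other networks. For classical algorithms that know the topology $G$, both problems take $\tT(\SQ(G))$ rounds, where $\SQ(G)$ is the shortcut quality of $G$.

We show that the two problems behave differently in the quantum model. On \emph{every} network, finding a minimum spanning tree, exactly or approximately, takes $\tT(\SQ(G))$ quantum rounds, even with unlimited entanglement. So does counting the components of a subgraph. Testing whether a subgraph is connected takes $\tOm(D+\sqrt{\SQ(G)})$ quantum rounds on every network of diameter $D$, and this bound is attained for all values of $D$ and $\SQ(G)$. In particular, on some networks of logarithmic diameter a quantum algorithm tests connectivity quadratically faster than any classical algorithm, and quadratically faster than any quantum algorithm can find a spanning tree.

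The lower bounds follow a cut that moves through the network over time. Our simulation hands over entire quantum memories as the cut moves, and we show that this costs little information although it may cost many qubits.
\end{abstract}

\section{Introduction}

We study the number of rounds that a quantum network needs to find a spanning tree or to test connectivity, as a function of the network. The network is a connected undirected graph $G=(V,E)$ with $n$ nodes and diameter $D$. The input sits on the edges, and each node sees the part on its incident edges. We consider four tasks. In the first three the input is a set $H\subseteq E$, which we identify with the graph $(V,H)$.
\begin{itemize}
\item $\CONN$: every node outputs whether $H$ is connected.
\item $\COMP$: every node outputs the number of connected components of $H$.
\item $\TREE$: $H$ is promised to be connected, and every node marks its incident edges in one common spanning tree of $H$.
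\item $\MST_\alpha$, for $1\le\alpha\le n^{O(1)}$: the edges have integer weights in $[1,M]$, where $\lceil\alpha n\rceil\le M\le n^{O(1)}$. The nodes mark a spanning tree of weight at most $\alpha$ times the minimum. As in~\cite{DHK12,HWZ21}, every node also outputs the weight of this tree.
\end{itemize}

We work in the quantum CONGEST model. Rounds are synchronous, and in each round every edge carries $B=\Theta(\log n)$ qubits in each direction. The nodes know $G$, have unlimited local computing power, and may share any entangled state that is independent of the input. Both the knowledge of $G$ and the entanglement make our lower bounds stronger. We write $Q(P,G)$ for the least $T\ge1$ such that some $T$-round algorithm solves the task $P$ on $G$ with probability at least $2/3$ on every input. We write $R(P,G)$ for the same quantity with classical messages and public randomness. The symbols $\tO,\tOm,\tT$ hide factors polylogarithmic in $n$, with constants that do not depend on $G$.

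The classical complexity of these tasks is well understood. They can be solved in $\tO(D+\sqrt n)$ rounds~\cite{KP98}, and there are networks of small diameter on which this is optimal~\cite{PR00,Elk06,DHK12}. Many networks are far easier, and Garay, Kutten and Peleg~\cite{GKP98} asked for the graph parameter that governs the complexity on each individual network. Haeupler, Wajc and Zuzic~\cite{HWZ21} answered this for known topologies. The parameter is the \emph{shortcut quality} $\SQ(G)$, which comes from the shortcuts of Ghaffari and Haeupler~\cite{GH16} and is defined in Section~\ref{sec:graph}.

In the quantum model only the worst case has been settled. The classical lower bounds reduce from set disjointness, which has a quadratic quantum speedup. Elkin, Klauck, Nanongkai and Pandurangan~\cite{EKNP14} asked whether natural global problems inherit such a speedup. They constructed networks of logarithmic diameter on which spanning tree and connectivity problems still need $\tOm(\sqrt n)$ quantum rounds. Speedups were later found for other problems, such as computing the diameter~\cite{LM18,vAdV22}. For our four tasks we know of no earlier quantum lower bound beyond $\Omega(D)$ that applies to every network, and of no earlier quantum speedup on any network. This leaves the quantum form of the question of Garay, Kutten and Peleg:
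\begin{quote}
\textit{Is shortcut quality still the barrier on every network when the nodes are quantum? If it is not, by how much can it be beaten?}
\end{quote}

The worst-case result does not indicate the answer. Consider many long paths whose left ends are controlled by Alice and whose right ends are controlled by Bob. If each player can wire the ends together by an arbitrary matching, as in~\cite{EKNP14}, then connectivity encodes a function that is hard for quantum protocols. If each player has only a star, then connectivity merely asks whether some path is detached at both ends, and Grover search applies. A lower bound for all networks must work with whatever wiring the network provides.

In this work we answer both parts of the question, up to polylogarithmic factors.

\subsection{Overview of our results}

For finding a tree and for counting, quantum communication does not help on any network.

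\begin{thm}\label{thm:tree}
For every network $G$ and every $1\le \alpha\le n^{O(1)}$,
\[
Q(\MST_\alpha,G)=\tT(\SQ(G)),\qquad Q(\COMP,G)=\tT(\SQ(G)),\qquad Q(\TREE,G)+D=\tT(\SQ(G)).
\]
\end{thm}

The upper bounds are the classical ones from~\cite{HWZ21}, so those algorithms are optimal on every network even against quantum competitors. The term $D$ is needed for $\TREE$, which is trivial when $G$ is itself a tree.

For testing connectivity we prove a weaker bound.

\begin{thm}\label{thm:conn-lb}
For every network $G$, we have $Q(\CONN,G)=\tOm\big(D+\sqrt{\SQ(G)}\big)$.
\end{thm}

The square root cannot be removed. Recall that $R(\CONN,G)=\tT(\SQ(G))$ on every network.

\begin{thm}\label{thm:conn-ub}
\begin{enumerate}
\item[(a)] For all integers $1\le\sigma\le s$ there is a network $G$ with $s^{O(1)}$ nodes, $D=\tT(\sigma)$ and $\SQ(G)=\Theta(s)$ on which $Q(\CONN,G)=\tT\big(D+\sqrt{\SQ(G)}\big)$. In particular, there are networks of diameter $O(\log n)$ with
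\[
R(\CONN,G)=\tT(n^{1/3})\qquad\text{and}\qquad Q(\CONN,G)=\tT(n^{1/6}).
\]
\item[(b)] For every constant $\epsilon>0$ there are networks of constant diameter with $\SQ(G)=n^{\Omega(1)}$ and $Q(\CONN,G)=\tO(\SQ(G)^{1/2+\epsilon})$.
\item[(c)] There are networks with $R(\CONN,G)=\tT(\sqrt n)$ and $Q(\CONN,G)=\tT(n^{1/3})$.
\end{enumerate}
The algorithms use no prior entanglement.
\end{thm}

Thus the largest quantum speedup for connectivity on any network is quadratic. Classically, all four tasks have the same complexity on every network, up to the additive term $D$~\cite{HWZ21}. In the quantum model, deciding whether $H$ has a spanning tree can be polynomially easier than finding one.

The networks of~\cite{EKNP14} have logarithmic diameter and admit no speedup for connectivity. So $D$ and $\SQ(G)$ do not determine $Q(\CONN,G)$, and Theorem~\ref{thm:conn-lb} is the best possible lower bound in these two parameters. We do not give a parameter that determines $Q(\CONN,G)$ on every network.

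We also single out the simulation behind Theorem~\ref{thm:conn-lb}. A \emph{layering} of $G$ is a map $\phi:V\to\mathbb Z$. We call $\phi(v)$ the \emph{level} of $v$, and we define
\[
\cost(\phi)=\sum_{uv\in E}\max\{|\phi(u)-\phi(v)|-1,\,0\}.
\]

\begin{thm}\label{thm:sim}
Let $\phi$ be a layering of cost $W$. Consider a $T$-round quantum algorithm in which the inputs at levels $\le0$ depend only on a string $x$, the inputs at levels $\ge 2T+1$ depend only on a string $y$, and all other inputs are fixed. Then there is an entanglement-assisted two-party protocol $\Pi$ on $(x,y)$ with $2T$ messages in which Bob obtains the outputs of the nodes at levels $\ge 2T+1$, and
\[
\QIC(\Pi,\mu)\le 3BW\qquad\text{for every input distribution }\mu.
\]
\end{thm}

Here $\QIC$ is the quantum information cost of Touchette~\cite{Tou14}.

\subsection{Overview of our proof techniques}

Think of a front that starts at level $0$ and advances by one level per round. A message can overtake the front only on an edge that skips levels, so at most $\cost(\phi)$ messages ever do. This argument underlies the classical lower bounds of~\cite{PR00,DHK12}. We use the form given by Chattopadhyay, Langberg, Li and Rudra~\cite{CLLR17}, who derive layerings from cuts in the timed graph of an arbitrary network. It is closely related to the moving cuts of~\cite{HWZ20,HWZ21}.

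Our first step is to find a hard instance inside an arbitrary network. We find $m$ disjoint pieces, each of which can be attached to the rest of the graph by an edge at a low level or by an edge at a high level. Alice controls the low edges and Bob the high ones. For $T$-round algorithms, the layering has cost $\tO(Tm/\SQ(G))$. This is essentially the disjointness gadget of~\cite{HWZ21}. We include a short construction of it from a moving cut.

For Theorem~\ref{thm:tree} we show that $\Omega(m)$ bits of information must overtake a front. For $\COMP$ this follows from the inner product argument of Cleve, van Dam, Nielsen and Tapp~\cite{CDNT98}. For $\TREE$ the algorithm has much freedom, since it may break the cycles of $H$ anywhere. We show that whichever side drops many edges must know a lot about the edges missing on the other side. Otherwise it disconnects $H$, except with probability $2^{-\Omega(m)}$.

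For $\CONN$ the gadget encodes only disjointness. The $\Omega(\sqrt m)$ quantum lower bound for disjointness~\cite{Raz03} is useless here when $m$ is much larger than $\SQ(G)^2$. We need the stronger bound $\Omega(m/r)$ for protocols with $r$ messages~\cite{BGKMT18,YZ26}. The obstacle is that the classical simulation lets both players keep a copy of the middle of the network, and quantum memories cannot be copied. For this reason~\cite{EKNP14} introduced a model with a third party, to which bounds for two-party protocols do not automatically transfer. We instead let Bob hold the middle and send Alice the entire memory of each node that the front passes. These messages may be huge. However, whatever they reveal about $x$ must earlier have overtaken Alice's front, and whatever they reveal about $y$ must have overtaken a second front that starts on Bob's side. Hence their information cost is small, and the bound for $r$ messages holds for information cost.

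For Theorem~\ref{thm:conn-ub} we use networks made of many long paths, a few hubs and several trees above the hubs. Only a few of the paths are needed to determine how the hubs are connected. We find them by random sampling, with each tree running its own Grover search.

\subsection*{Organization of the paper}

Section~\ref{sec:prelims} collects definitions and known results. Section~\ref{sec:sim} proves Theorem~\ref{thm:sim}, and Section~\ref{sec:gadget} constructs the hard instances. Theorem~\ref{thm:tree} is proved in Section~\ref{sec:tree}. Theorems~\ref{thm:conn-lb} and~\ref{thm:conn-ub} are proved in Section~\ref{sec:conn}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notations}

Logarithms are in base $2$. We write $|x|$ for the number of ones in a string $x$, and $|C|$ for the number of qubits in a register $C$.

By the usual purification, an algorithm has the following form. Each node has a read-only input register and a finite workspace. The workspaces start in a joint pure state $\ket\psi$ that is independent of the input. In each round, every node applies to its workspace a unitary controlled by its input register, and then passes a $B$-qubit register to each neighbor. After the last round every node applies one more such unitary and measures its output register.

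\subsection{The timed graph}

The timed graph of $G$ has a vertex $(v,t)$ for each node $v$ and time $t$. It has an arc from $(u,t-1)$ to $(v,t)$ for each possible message, and memory arcs from $(v,t-1)$ to $(v,t)$. Given a layering $\phi$, put
\[
\cL_t=\{v\in V:\phi(v)\le t\}.
\]
The pairs $(v,t)$ with $v\in\cL_t$ form a cut of the timed graph that no memory arc leaves. A message sent in round $t$ from $u$ to $v$ \emph{escapes from $\cL$} if $u\in\cL_{t-1}$ and $v\notin\cL_t$. The following count is from~\cite{CLLR17}.

\begin{claim}\label{claim:escape}
At most $\cost(\phi)$ messages escape from $\cL$, over all rounds.
\end{claim}
\begin{proof}
A message from $u$ to $v$ escapes only if $\phi(u)<t<\phi(v)$. On a given edge this can happen in only one direction, and for at most $\max\{|\phi(u)-\phi(v)|-1,0\}$ values of $t$.
\end{proof}

We refer to the term $\max\{|\phi(u)-\phi(v)|-1,0\}$ as the cost of the edge $uv$. A path with at most $j$ edges whose ends differ by $\delta$ in level has cost at least $\delta-j$.

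\begin{claim}\label{claim:scale}
For every integer $\rho\ge1$, the layering $\lfloor\phi/\rho\rfloor$ has cost at most $\cost(\phi)/\rho$.
\end{claim}
\begin{proof}
A level difference $\delta\ge1$ becomes at most $\lceil\delta/\rho\rceil\le1+(\delta-1)/\rho$.
\end{proof}

\subsection{Graph background}\label{sec:graph}

Let $P_1,\dots,P_k$ be disjoint sets of nodes, called parts, each inducing a connected subgraph. A \emph{shortcut} assigns to each $P_i$ a set of edges $E_i$. It has \emph{dilation} $d$ if any two nodes of $P_i$ are joined by a path of at most $d$ edges in $G[P_i]\cup E_i$. It has \emph{congestion} $c$ if each edge lies in at most $c$ of the sets $E_i$. The shortcut quality $\SQ(G)$ is the least $q$ such that every family of parts has a shortcut with $c+d\le q$. Taking the single part $V$ shows that $\SQ(G)\ge D$.

\begin{thm}[Haeupler, Wajc and Zuzic~\cite{HWZ21}]\label{thm:hwz}
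The following hold for every network $G$.
\begin{enumerate}
\item[(i)] $R(\MST_1,G)=\tO(\SQ(G))$ and $R(\CONN,G)=\tT(\SQ(G))$.
\item[(ii)] There are an integer $\beta$ with $\SQ(G)=\tO(\beta+D)$, some $k\ge1$ vertex-disjoint paths with ends $s_i,t_i$, and integer edge lengths $\ell_e\ge1$, such that $\sum_e(\ell_e-1)<k$ and $\dist_\ell(s_i,t_j)\ge\beta$ for all $i,j$.
\end{enumerate}
\end{thm}

Part (ii) is their equivalence between shortcut quality and moving cuts. Setting $\phi(v)=\min\{\beta,\min_i\dist_\ell(s_i,v)\}$ gives a layering with levels in $[0,\beta]$ and cost less than $k$, in which each of the $k$ paths runs from level $0$ to level $\beta$.

\subsection{Quantum background}

We use the following standard properties of quantum mutual information~\cite{Wil13}: data processing, invariance under local isometries, the chain rule, and
\begin{equation}\label{eq:cmi}
0\le I(R;SC)-I(R;S)=I(R;C\mid S)\le 2|C|.
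\end{equation}
Moreover, if the state of $RCSS'$ is pure, then
\begin{equation}\label{eq:dual}
I(R;C\mid S)=I(R;C\mid S').
\end{equation}

In a two-party protocol, Alice and Bob share an entangled pure state, and they alternately apply a local isometry and send a register. Given a distribution $\mu$, start their input registers and a reference register $R$ in the state $\sum_{x,y}\sqrt{\mu(x,y)}\,\ket x\ket y\ket{xy}_R$. The \emph{quantum information cost}~\cite{Tou14} is
\[
\QIC(\Pi,\mu)=\frac12\sum_{j}I(R;C_j\mid S_j),
\]
where $C_j$ is the $j$th message and $S_j$ is everything that its receiver holds before it arrives.

Let $\mu_0$ be uniform on $\{00,01,10\}$. For $x,y\in\{0,1\}^m$, let $\DISJ_m(x,y)=1$ if there is no $i$ with $x_i=y_i=1$, and $0$ otherwise.

\begin{thm}[\cite{Tou14,YZ26}]\label{thm:disj}
If $\Pi$ has at most $r$ messages and computes $\DISJ_m$ with error at most $1/3$ on every input, then $\QIC(\Pi,\mu_0^m)=\Omega(m/r)$.
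\end{thm}

The case $m=1$ is Theorem~1.1 of Yao and Zhou~\cite{YZ26}. The reduction to that case is due to Touchette, and we recall it in Appendix~\ref{app:sum}. The earlier bound of Braverman, Garg, Ko, Mao and Touchette~\cite{BGKMT18} is weaker by a factor $\log^8 r$ and would also suffice for us.

Finally we need Grover search in the following form.

\begin{thm}[\cite{BBHT98}]\label{thm:grover}
Suppose we have a phase oracle for the marked items in a list of length $N$. With probability at least $1-n^{-3}$, we can decide whether some item is marked using $O(\sqrt N\log n)$ calls. With the same probability, we can find all marked items using $O(\sqrt{\kappa N}\log n)$ calls, provided there are at most $\kappa$ of them.
\end{thm}

The second statement follows by summing the expected cost $O(\sqrt{N/j})$ of finding one of $j$ remaining items, then truncating and repeating.

\section{From networks to two parties}\label{sec:sim}

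We start with a bound on what can be learned ahead of the front.

\begin{lemma}\label{lem:leak}
Let $\phi$ be a layering of cost $W$, and let $X$ be a classical random variable. Suppose that the registers of the nodes outside $\cL_0$ are initially independent of $X$. Let $O_t$ consist of the registers of the nodes outside $\cL_t$ after round $t$. Then $I(X;O_t)\le2BW$ for all $t$.
\end{lemma}
\begin{proof}
We have $I(X;O_0)=0$. We obtain $O_t$ from $O_{t-1}$ by applying a unitary to it, discarding some of its registers, and adding the messages that escape in round $t$. The unitaries applied inside $\cL_{t-1}$ do not affect the joint state of $X$ and $O_{t-1}$. So by~\eqref{eq:cmi} the mutual information grows by at most $2B$ per escaping message, and Claim~\ref{claim:escape} applies.
\end{proof}

Now we prove Theorem~\ref{thm:sim}. We account for the information cost as a flow into and out of one player's registers, a viewpoint developed by Lauri\`ere and Touchette~\cite{LT17}.

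\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Define a second front by
\[
\cU_t=\{v\in V:\phi(v)\ge2T+1-t\}.
\]
These are the sets $\cL_t$ of the mirrored layering $2T+1-\phi$, so at most $W$ messages escape from $\cU$. For $t\le T$ the sets $\cL_t$ and $\cU_t$ are disjoint.

\emph{The protocol.} After simulating round $t$, Alice holds the registers of the nodes in $\cL_t$ and Bob holds those of all other nodes. At the start they share $\ket\psi$ accordingly. Alice writes the inputs of $\cL_0$ using $x$, and Bob writes the other inputs using $y$. Each keeps the original input register.

To simulate round $t$, Alice applies the unitaries of the nodes in $\cL_{t-1}$. She sends Bob a register $M_t$ consisting of the messages that escape from $\cL$ in this round. Bob applies the unitaries of the other nodes. He sends Alice a register $N_t$ consisting of the memories of the nodes in $\cL_t\setminus\cL_{t-1}$ and all the messages he holds that are addressed to $\cL_t$. This restores the invariant. After round $T$, Bob holds the nodes of $\cU_0$ and produces their outputs.

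\emph{The information cost.} Let $J$ denote the mutual information between $R$ and all of Bob's registers. Local isometries do not change $J$. When $M_t$ arrives, $J$ grows by
\[
f_t=I(R;M_t\mid\text{Bob's other registers}).
\]
When $N_t$ leaves, $J$ drops by
\[
g_t=I(R;N_t\mid\text{Bob's other registers})=I(R;N_t\mid\text{Alice's registers}),
\]
where the second equality is~\eqref{eq:dual}. Therefore
\begin{equation}\label{eq:balance}
\QIC(\Pi,\mu)=\frac12\sum_t(f_t+g_t),\qquad\sum_tg_t=J_{\mathrm{start}}-J_{\mathrm{end}}+\sum_tf_t.
\end{equation}
By~\eqref{eq:cmi} and Claim~\ref{claim:escape}, $\sum_tf_t\le2BW$.

It remains to bound $J_{\mathrm{start}}-J_{\mathrm{end}}$. Let $Z_t$ consist of Bob's original input register and the registers of the nodes in $\cU_t$ after round $t$. The state $\ket\psi$ is independent of $R$ and of the inputs, and all the registers that Bob wrote using $y$ lie in $Z_0$. Hence $I(R;Z_0)=J_{\mathrm{start}}$.

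We obtain $Z_t$ from $Z_{t-1}$ by applying a unitary to it, removing the messages that escape from $\cU$ in round $t$, and adding further registers. By~\eqref{eq:cmi}, removing a message lowers the mutual information with $R$ by at most $2B$, and adding registers cannot lower it. Thus $I(R;Z_T)\ge J_{\mathrm{start}}-2BW$. Since $\cU_T$ is disjoint from $\cL_T$, Bob holds $Z_T$ at the end, and so $J_{\mathrm{end}}\ge J_{\mathrm{start}}-2BW$.

Now~\eqref{eq:balance} gives $\sum_tg_t\le4BW$ and $\QIC(\Pi,\mu)\le3BW$.
\end{proof}

We also record the usual diameter bound.

\begin{claim}\label{claim:diam}
Each of $\CONN$, $\COMP$ and $\MST_\alpha$ needs at least $D-1$ quantum rounds.
\end{claim}
\begin{proof}
Let $u$ and $v$ be at distance $D$. For $\CONN$ and $\COMP$, consider $H=E$ and the input obtained from it by deleting the edges at $u$. For $\MST_\alpha$, consider unit weights and the input obtained by raising the weights at $u$ to $\lceil\alpha n\rceil$. In each case no output of $v$ is correct for both inputs. Let a uniform bit $X$ choose between them. The layering $\dist(u,\cdot)-1$ has cost $0$, so by Lemma~\ref{lem:leak} the output of $v$ after fewer than $D-1$ rounds is independent of $X$. It then cannot be correct with probability $2/3$ on both inputs.
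\end{proof}

\section{Hard instances in every network}\label{sec:gadget}

\begin{defn}
A \emph{gadget} of size $m\ge 1$, gap $\gamma$ and cost $W$ in $G$ consists of:
\begin{itemize}
\item a spanning forest $F$ with components $K_0,K_1,\dots,K_m$;
\item for each $i\in\{1,\dots,m\}$, two edges $a_i,b_i$ of $G$, each joining $K_i$ to $K_0$;
\item a layering of cost at most $W$ in which both ends of every $a_i$ have level at most $0$, and both ends of every $b_i$ have level at least $\gamma$.
\end{itemize}
For $x,y\in\{0,1\}^m$ we put $H(x,y)=F\cup\{a_i:x_i=0\}\cup\{b_i:y_i=0\}$.
\end{defn}

The graph $H(x,y)$ has exactly $1+\sum_ix_iy_i$ components. Only nodes at levels $\le0$ see $x$, and only nodes at levels $\ge\gamma$ see $y$.

The next lemma is a version of the gadget construction of~\cite{HWZ21}. Our proof rests on one observation: the lowest third of the levels has few relevant components, because each of them must pay for a short route to the top.

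\begin{lemma}\label{lem:gadget}
Let $\beta\ge100D$. Suppose that $G$ has a layering with levels in $[0,\beta]$ and cost less than $k$, and $k$ vertex-disjoint paths from level $0$ to level $\beta$. Then for some $m\ge 1$ it has a gadget of size $m$, cost $m$ and gap at least $\beta/20$.
\end{lemma}
\begin{proof}
Apply Claim~\ref{claim:scale} with $\rho=4$. We get a layering $\phi$ of cost less than $k/4$, and the paths run from level $0$ to level $\beta'=\lfloor\beta/4\rfloor\ge25D$. Discard every path that contains an edge of positive cost. This discards fewer than $k/4$ paths.

Let $s=\lfloor\beta'/3\rfloor\ge8D$. Let $V^-$ be the union of the components of $G[\{v:\phi(v)\le s\}]$ that contain a node of level $0$. Let $V^+$ be the union of the components of $G[\{v:\phi(v)\ge\beta'-s\}]$ that contain a node of level $\beta'$.

Fix a component $C$ of $G[V^-]$. Take a path with at most $D$ edges from a level-$0$ node of $C$ to a node of level $\beta'$, and stop it at its first node outside $C$. That node has level greater than $s$. So the stopped path has cost more than $s-D\ge2D$, and each of its edges has an end in $C$. No edge has ends in two different components of $G[V^-]$. Hence $G[V^-]$ has fewer than $k/(8D)$ components. By symmetry, so does $G[V^+]$.

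Join each of these fewer than $k/(4D)$ components to a fixed node of $V^-$ by a path with at most $D$ edges. These connecting paths have fewer than $k/4$ inner nodes in total. Together with $V^-\cup V^+$, their inner nodes form a set $Z$ that induces a connected subgraph. Discard each of our paths that contains an inner node of a connecting path. Then $m>k/2$ paths remain, and $\cost(\phi)<m$.

On the $i$th remaining path, take the subpath from its last node in $V^-$ to the first later node in $V^+$. Call its first edge $a_i$ and its last edge $b_i$. Levels change by at most one along each edge of this subpath. So it has inner nodes, the ends of $a_i$ have level at most $s+1$, and the ends of $b_i$ have level at least $\beta'-s-1$. The inner nodes avoid $Z$.

Start with a spanning tree of $G[Z]$ and the interiors of the $m$ subpaths. Repeatedly attach an uncovered node to a covered neighbor. This yields the forest $F$. After subtracting $s+1$ from all levels, the gap is
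\[
\beta'-2s-2\ \ge\ \frac{\beta}{12}-\frac73\ \ge\ \frac\beta{20}.\qedhere
\]
\end{proof}

We will use the gadget after adapting it to the running time.

\begin{lemma}\label{lem:hard}
Fix a constant $m_0$. For every network $G$ and every $T\ge1$, either $\SQ(G)=\tO(T+D)$, or $G$ has a gadget of some size $m\ge m_0$, gap $2T+1$ and cost
\[
W=\tO\!\left(\frac{Tm}{\SQ(G)}\right).
\]
\end{lemma}
\begin{proof}
Take $\beta$ from Theorem~\ref{thm:hwz}(ii). If $\beta<100(D+T+m_0)$, the first alternative holds. Otherwise Lemma~\ref{lem:gadget} gives a gadget of size $m$, cost $m$ and integer gap $\gamma\ge\beta/20\ge5(D+T+m_0)$. In particular $\SQ(G)=\tO(\gamma)$.

A shortest path from $a_1$ to $b_1$ has cost at least $\gamma-D$, so $m\ge\gamma-D\ge m_0$. Now apply Claim~\ref{claim:scale} with $\rho=\lfloor\gamma/(2T+1)\rfloor$. The new gap is at least $2T+1$, and the new cost is at most $m/\rho\le6Tm/\gamma$.
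\end{proof}

\section{Spanning tree bounds}\label{sec:tree}

Throughout this section we fix a gadget of size $m$, gap $2T+1$ and cost $W$, where $m$ is at least a sufficiently large absolute constant $m_0$. The fronts $\cL_t$ and $\cU_t$ are defined from its layering as in Section~\ref{sec:sim}.

\subsection{Finding a tree}

\begin{prop}\label{prop:tree}
If $\TREE$ can be solved on $G$ in $T$ quantum rounds, then $BW=\Omega(m)$.
\end{prop}
\begin{proof}
Draw the pairs $(X_i,Y_i)$ independently. Each equals $(1,0)$ with probability $1/10$, equals $(0,1)$ with probability $1/10$, and equals $(0,0)$ otherwise. Then $H=H(X,Y)$ is connected and has $(n-1)+(m-|X|-|Y|)$ edges. A correct output therefore leaves out exactly $m-|X|-|Y|$ edges of $H$.

Let $S$ be the set of edges of $H$ that are left unmarked by an endpoint outside $\cL_T$. Let $S'$ be the set of those left unmarked by an endpoint outside $\cU_T$. Since $\cL_T\cap\cU_T=\emptyset$, every edge that is left out lies in $S\cup S'$.

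For $m\ge m_0$, with probability at least $1/2$ the output is correct and $|X|,|Y|\le m/8$. In that case $|S|+|S'|\ge3m/4$. The two players have symmetric roles, so we may assume that the following event has probability at least $1/4$:
\[
\mathcal E:\qquad |Y|\le m/8,\qquad|S|\ge3m/8,\qquad H(X,Y)\setminus S\text{ is connected}.
\]

Let $F_y=F\cup\{b_i:y_i=0\}$. This is a forest with $|y|+1$ components. Both ends of each $a_i$ lie in $\cL_0$, so $S\subseteq F_Y$, and $S$ is determined by $Y$ and the outputs outside $\cL_T$. Applying Lemma~\ref{lem:leak} for each fixed value of $Y$ gives
\begin{equation}\label{eq:small-info}
I(X;S\mid Y)\le2BW.
\end{equation}

We next show that $\mathcal E$ would be very unlikely if $S$ were independent of $X$ given $Y$. Fix $y$ with $|y|\le m/8$ and a set $S\subseteq F_y$ with $|S|\ge3m/8$. The forest $F_y\setminus S$ has $|y|+|S|+1$ components. For each component $C$, let
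\[
N(C)=\{i: a_i\text{ has exactly one end in }C\}.
\]
If $H(x,y)\setminus S$ is connected, then every $N(C)$ contains an index $i$ with $x_i=0$.

Each index lies in at most two of the sets $N(C)$. So at most $2|y|$ components have an index $i\in N(C)$ with $y_i=1$, and fewer than $m/8$ components have $|N(C)|>16$. At least $|S|-|y|-m/8\ge m/8$ components are of neither kind. The set $N(C)$ of such a component meets at most $16$ other sets. We can therefore choose at least $m/136$ of these components whose sets $N(C)$ are pairwise disjoint.

Given $Y=y$, the bits $X_i$ with $y_i=0$ are independent, and each equals $1$ with probability $1/9$. Hence
\[
\Pr\big[H(X,y)\setminus S\text{ is connected}\ \big|\ Y=y\big]\le(1-9^{-16})^{m/136}=2^{-cm}
\]
for an absolute constant $c>0$.

The quantity $I(X;S\mid Y)$ is the relative entropy between the true distribution of $(X,Y,S)$ and the distribution in which $X$ and $S$ are drawn independently given $Y$. The event $\mathcal E$ has probability at least $1/4$ under the first and at most $2^{-cm}$ under the second. By data processing, $I(X;S\mid Y)\ge cm/4-1$. Together with~\eqref{eq:small-info}, this proves the proposition.
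\end{proof}

\subsection{Counting components}

\begin{prop}\label{prop:comp}
If $\COMP$ can be solved on $G$ in $T$ quantum rounds, then $BW=\Omega(m)$.
\end{prop}
\begin{proof}
We run the argument of~\cite{CDNT98} on the network. Let $\Gamma_{xy}$ be the unitary that the algorithm applies to all the workspaces on input $H(x,y)$. Fix a node, and let $\Lambda$ multiply by $(-1)^{j-1}$ when its output register holds $j$. The correct output is $1+\sum_ix_iy_i$, so
\[
\bra\psi\Gamma_{xy}^\dagger\Lambda\Gamma_{xy}\ket\psi=(-1)^{x\cdot y}(1-2\epsilon_{xy})\qquad\text{with }0\le\epsilon_{xy}\le1/3.
\]
Running the algorithm, applying $\Lambda$, and running the algorithm backwards is itself a network algorithm with $2T$ rounds.

Let $\ket y$ denote the contents of the input registers of $\cU_0$ on input $y$, and put
\[
\ket{\chi_x}=2^{-m/2}\sum_y(-1)^{x\cdot y}\ket y .
\]
These $2^m$ states are orthonormal. Choose $X$ uniformly, and run the $2T$-round algorithm with the input registers of $\cU_0$ in the state $\ket{\chi_0}$. When $X=x$, the final state has inner product
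\[
2^{-m}\sum_y(1-2\epsilon_{xy})\ge1/3
\]
with $\ket{\chi_x}\ket\psi$. So a joint measurement of these input registers returns $X$ with probability at least $1/9$. By Fano's inequality they hold at least $m/9-1$ bits of information about $X$. They lie outside $\cL_{2T}$, so Lemma~\ref{lem:leak} gives $m/9-1\le2BW$.
\end{proof}

\subsection{The tight bounds}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
An exact minimum spanning tree for weight $1$ on $H$ and weight $2$ elsewhere solves both $\TREE$ and $\COMP$. Indeed, its weight is $n-2$ plus the number of components of $H$. So the upper bounds follow from Theorem~\ref{thm:hwz}(i) and $D\le\SQ(G)$.

Suppose that $\TREE$ or $\COMP$ can be solved in $T$ rounds, and apply Lemma~\ref{lem:hard}. In its second alternative, Proposition~\ref{prop:tree} or~\ref{prop:comp} gives $m=O(BW)=\tO(Tm/\SQ(G))$. So in both alternatives $\SQ(G)=\tO(T+D)$.

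An algorithm for $\MST_\alpha$ also solves $\TREE$. Give weight $1$ to the edges of $H$ and weight $\lceil\alpha n\rceil$ to the others. If $H$ is connected, a spanning tree of weight at most $\alpha(n-1)$ lies inside $H$. So $\SQ(G)=\tO(T+D)$ holds for $\MST_\alpha$ as well. For $\COMP$ and $\MST_\alpha$, Claim~\ref{claim:diam} gives $D\le T+1$.
\end{proof}

\section{Connectivity bounds}\label{sec:conn}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:conn-lb}]
Let $T=Q(\CONN,G)$. By Claim~\ref{claim:diam}, $D\le T+1$. Apply Lemma~\ref{lem:hard}. In its first alternative $\SQ(G)=\tO(T)$, and we are done.

In the second alternative, $H(x,y)$ is connected exactly when $\DISJ_m(x,y)=1$. So Theorem~\ref{thm:sim} gives a protocol for $\DISJ_m$ with $2T$ messages, error at most $1/3$ and information cost at most $3BW$. By Theorem~\ref{thm:disj},
\[
\frac mT=O(BW)=\tO\!\left(\frac{Tm}{\SQ(G)}\right).
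\]
Hence $\SQ(G)=\tO(T^2)$.
\end{proof}

\subsection{The networks}

Our networks are variants of the classical lower bound networks of~\cite{PR00,Elk06,DHK12}. Fix integers $d\ge2$, $h\ge1$ and $\sigma\ge1$. Put $\lambda=d^h$, fix an integer $1\le p\le\lambda$, and put
\[
k=phd\sigma\lambda .
\]
The network $G(d,h,\sigma,p)$ consists of the following.
\begin{itemize}
\item There are $\lambda$ \emph{hubs} $u_0,\dots,u_{\lambda-1}$.
\item There are $k$ \emph{rows}. Each is a path on positions $0,1,\dots,(\lambda-1)\sigma$. The node at position $j\sigma$ is \emph{port} $j$ of the row and is adjacent to $u_j$. The part of a row between consecutive ports is a \emph{stretch}.
\item There are $p$ \emph{highways}. Each is a complete $d$-ary tree of height $h$ whose leaves, from left to right, are the hubs. Different highways share only their leaves.
\end{itemize}
There are $n=\Theta(k\lambda\sigma)$ nodes, and the diameter is $O(\sigma+h)$ and $\Omega(\sigma)$.

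\begin{lemma}\label{lem:sq}
The shortcut quality of $G(d,h,\sigma,p)$ is $\Theta(\lambda\sigma)$.
\end{lemma}
\begin{proof}
For the upper bound, give a breadth-first spanning tree of $G$ to each of the at most $\lambda$ parts that contain a hub. Every other part lies in one row or among the inner nodes of one highway. It has diameter $O(\lambda\sigma)$ and needs no further edges.

For the lower bound, define a layering. A row node has its position as its level, $u_j$ has level $j\sigma$, and an inner highway node has the level of its leftmost leaf. Only highway edges have positive cost. A highway has $\lambda/d^i$ nodes of height $i$, and the edges from each of them to its children cost at most $\sigma d^{i+1}/2$ in total. So the layering costs at most $ph\sigma\lambda d/2=k/2$.

Let $L=(\lambda-1)\sigma$ and take the rows as parts. Consider a shortcut with dilation at most $L/2$ and congestion $c$. The short path between the two ends of a row has cost at least $L/2$, all of it on shortcut edges. Summing over the rows gives $kL/2\le c\cdot k/2$, so $c\ge L$.
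\end{proof}

\subsection{The upper bound}

\begin{thm}\label{thm:alg}
On $G(d,h,\sigma,p)$, the task $\CONN$ can be solved without prior entanglement in
\[
\tO\!\left(\sigma+\frac{\sqrt{k\lambda}}p\right)=\tO\!\left(\sigma+\lambda\sqrt{d\sigma/p}\right)
\]
quantum rounds.
\end{thm}

We first set up some terms. A \emph{fragment} is a component of the graph obtained from $H$ by deleting the hubs. Each fragment lies in one row or one highway. A fragment \emph{touches} a hub if an edge of $H$ joins them, and it is \emph{stranded} if it touches no hub.

For a set $S$ of rows, let $\cP(S)$ be the finest partition of the hubs with the following property: the hubs touched by any one fragment of a highway, or of a row in $S$, lie in a single class. Then $H$ is connected if and only if no fragment is stranded and $\cP(\text{all rows})$ has one class. A row \emph{violates} a partition of the hubs if one of its fragments touches two different classes.

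The algorithm begins with $O(\sigma+h)$ classical rounds. In them, each hub $u_j$ learns two bits about every row: whether the edge to port $j$ is in $H$, and whether the whole stretch after port $j$ is in $H$. Local flooding also detects every stranded fragment that lies in a highway or contains no port. If there is one, all nodes are told and output ``no''.

We represent connections between hubs by \emph{links}. A link is a pair of hubs touched by a common fragment, and it is \emph{installed} once both hubs know about it. A set of links \emph{represents} a row or a highway if it connects the hubs touched by each of its fragments.

\begin{lemma}\label{lem:sweep}
Suppose that all hubs know a partition $\cP$ and that the root of a highway holds the index of a row. Using $\tO(1)$ deterministic rounds on the edges of this highway, the root can
\begin{enumerate}
\item[(i)] learn whether the row violates $\cP$;
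\item[(ii)] learn whether the row has a stranded fragment that contains a port;
\item[(iii)] install links that represent the row.
\end{enumerate}
Links that represent the highway itself can also be installed in $\tO(1)$ rounds.
\end{lemma}
\begin{proof}
The root sends the index down to the hubs. For a highway node $z$ with leaves $u_j,\dots,u_{j'}$, consider the portion of the row from port $j$ to port $j'$. The edges missing from $H$ cut this portion into pieces. The \emph{summary} of $z$ records:
\begin{itemize}
\item whether the portion is a single piece;
\item for its first piece and for its last piece, one hub touched by that piece, if there is one, which we call its representative (a single piece has a single representative);
\item whether the stretch after port $j'$ is entirely in $H$.
\end{itemize}
A summary has $O(\log n)$ bits, and each hub knows its own.

An inner node $z$ computes its summary from those of its children. It glues the end pieces of consecutive children wherever the stretch between them is in $H$. In each maximal chain of glued pieces, it records a link between every two consecutive representatives, and keeps one representative for the chain. By induction, the links recorded at or below $z$ connect the hubs touched by each piece of its portion. So the links recorded in the whole highway represent the row.

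For (i), each hub attaches the name of its class to its own name. A node raises a flag if it records a link between different classes, and flags are passed up to the root.

For (ii), a chain that contains neither end of the portion of $z$ is a whole fragment, and so is every chain at the root. Every fragment that contains a port appears in one of these two ways. A node raises a flag if such a chain has no representative.

For (iii), each link is sent down to its two hubs. A node sends at most two links into the subtree of each child, so at most $2h$ links cross any edge.

For the highway itself, each node passes up one hub that it can reach downwards in $H$, if there is one. It links consecutive hubs among those it receives over edges of $H$, and these links are sent down in the same way.
\end{proof}

\begin{lemma}\label{lem:merge}
In $\tO(\lambda/p)$ rounds, all hubs can learn the components of the graph of installed links.
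\end{lemma}
\begin{proof}
Every hub can announce $O(\log n)$ bits to all hubs in $O(\lambda/p+h)$ rounds. To do this, $u_j$ sends its announcement to the root of highway $j\bmod p$, which broadcasts it, with pipelining in both directions.

Now run Bor\r{u}vka's algorithm, starting from singleton classes. In each step, every hub that has an installed link leaving its class announces one such link. All hubs then merge the classes accordingly. Every class that is not yet a whole component is merged with another, so $\lceil\log\lambda\rceil$ steps suffice.
\end{proof}

The tests (i) and (ii) of Lemma~\ref{lem:sweep} give phase oracles in the standard way~\cite{LM18}. The root copies its index register down the highway in the computational basis. The nodes run the test reversibly, the root applies a sign, and all steps are undone. One oracle call takes $\tO(1)$ rounds. The highways have disjoint edges, and a hub uses only its classical data and a separate workspace for each highway. So the $p$ roots can run independent Grover searches at the same time.

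The main loop processes larger and larger random samples of rows and looks only for the violators. This kind of sampling goes back to Clarkson~\cite{Cla95} and to Karger, Klein and Tarjan~\cite{KKT95}. It has been combined with Grover search in centralized algorithms, for example in~\cite{AdW22}.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We first use public randomness. Assign each row to a uniformly random highway, independently. By a Chernoff bound, each highway receives $\tO(k/p)$ rows except with probability $n^{-3}$.

Independently, give each row $i$ a uniform number $\xi_i\in[0,1]$. Let $j^*=\lceil\log k\rceil$. For $0\le j\le j^*$ put
\[
q_j=2^{j-j^*}\qquad\text{and}\qquad S_j=\{i:\xi_i\le q_j\}.
\]
Put $S_{-1}=\emptyset$, and note that $S_{j^*}$ contains all rows. Let $\kappa=\lceil C(\lambda/p)\log n\rceil$ for a large constant $C$. After the classical start described above, the algorithm proceeds as follows.
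\begin{enumerate}
\item Each root searches its rows for a stranded fragment. If one is found, all nodes output ``no''.
\item The highways install the links that represent them, and the hubs compute $\cP(\emptyset)$ by Lemma~\ref{lem:merge}.
\item For $j=0,\dots,j^*$: each root finds all of its rows in $S_j\setminus S_{j-1}$ that violate $\cP(S_{j-1})$, using Theorem~\ref{thm:grover} with the bound $\kappa$. It installs their links, and the hubs recompute their partition by Lemma~\ref{lem:merge}.
\item All nodes are told whether the final partition has one class.
\end{enumerate}
A row that does not violate $\cP(S_{j-1})$ only has links inside its classes. So if all searches succeed, the hubs hold $\cP(S_j)$ after iteration $j$, and the answer is correct.

We now check that, with high probability, no root has more than $\kappa$ rows to find in any iteration. For $j=0$ the expected size of $S_0$ is at most $1$, and a Chernoff bound applies. Let $j\ge1$, and put $A=\lambda\ln\lambda+3\ln n$.

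Fix a partition that is violated by more than $A/q_{j-1}$ rows. The probability that $S_{j-1}$ contains none of these rows is at most $e^{-A}$. There are at most $\lambda^\lambda$ partitions, and no row of $S_{j-1}$ violates $\cP(S_{j-1})$. Hence, except with probability $n^{-3}$, at most $A/q_{j-1}$ rows violate $\cP(S_{j-1})$.

Condition on a set $S_{j-1}$ for which this holds. Each violating row lies in $S_j$ and is assigned to a given highway with probability
\[
\frac{q_j-q_{j-1}}{1-q_{j-1}}\cdot\frac1p\le\frac{2q_{j-1}}p,
\]
independently of the other rows. The expected number of rows that this highway must find is thus at most $2A/p\le8(\lambda/p)\ln n$. By a Chernoff bound, the number exceeds $\kappa$ with probability at most $n^{-3}$. A union bound over the highways, the iterations and the searches bounds the total failure probability by $O(n^{-2}\log n)$.

Step 1 takes $\tO(\sqrt{k/p})$ rounds, and step 2 takes $\tO(\lambda/p)$ rounds. Each of the $O(\log n)$ iterations of step 3 takes
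\[
\tO\!\left(\sqrt{\kappa k/p}+\kappa+\lambda/p\right)=\tO\!\left(\sqrt{k\lambda}/p\right)
\]
rounds, since $k\ge\lambda\ge p$. Every step is cut off at its time bound. The classical start and the announcements of the answer take $O(\sigma+h)$ rounds.

Finally, we remove the public randomness by Newman's argument~\cite{New91}. There are only $2^{|E|}$ inputs. By Hoeffding's inequality, there is a list of $O(|E|)$ random strings on which the average error is at most $1/3$ for every input. One node picks a string from the list and broadcasts its index in $O(D)$ rounds.
\end{proof}

\subsection{Some tight bounds}

\begin{proof}[Proof of Theorem~\ref{thm:conn-ub}]
In each case, Lemma~\ref{lem:sq} and Theorem~\ref{thm:hwz}(i) give $\SQ(G)=\Theta(\lambda\sigma)$ and $R(\CONN,G)=\tT(\lambda\sigma)$.

For (a), take $d=2$ and $p=\lambda$, where $\lambda\ge2$ is a power of two with $\lambda\sigma=\Theta(s)$. Theorem~\ref{thm:alg} gives $\tO(\sigma+\sqrt{\lambda\sigma})=\tO(D+\sqrt{\SQ(G)})$ rounds, which matches Theorem~\ref{thm:conn-lb}. For $\sigma=1$ we have $n=\Theta(\lambda^3\log\lambda)$ and $D=O(\log n)$.

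For (b), take $\sigma=1$, $p=\lambda$ and a constant $h\ge1/(2\epsilon)$, and let $d$ grow. The diameter is $O(h)$, and $n=O(\lambda^4)$. Theorem~\ref{thm:alg} gives $\tO(\sqrt{\lambda d})=\tO(\lambda^{1/2+1/(2h)})$ rounds.

For (c), take $d=2$, $p=1$ and $\sigma=\lambda^2$. Then $n=\tT(\lambda^6)$, $\SQ(G)=\Theta(\lambda^3)$ and $D=\Theta(\lambda^2)$. Theorem~\ref{thm:alg} gives $\tO(\lambda^2)$ rounds, which matches Claim~\ref{claim:diam}.
\end{proof}

The hubs of these networks have large degree. We do not know whether connectivity has a polynomial quantum speedup on any network of bounded degree.

\appendix

\section{A direct sum for disjointness}\label{app:sum}

Yao and Zhou~\cite[Theorem~1.1]{YZ26} prove the following. Every entanglement-assisted protocol $\Pi'$ that has at most $r$ messages and computes the two-bit function $\AND$ with error at most $1/3$ on all four inputs satisfies $\QIC(\Pi',\mu_0)=\Omega(1/r)$. We recall from~\cite{Tou14} how this implies Theorem~\ref{thm:disj}.

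\begin{proof}[Proof of Theorem~\ref{thm:disj}]
Under $\mu_0^m$ the reference register splits as $R=R_1\cdots R_m$, with $R_i$ purifying coordinate $i$. For each $j$ we define a protocol $\Pi_j$ for $\AND$.

For every $i\ne j$, the players share in advance the state $\sum_{x,y}\sqrt{\mu_0(x,y)}\,\ket x\ket y\ket{xy}_{R_i}$. Alice holds the first register and Bob the second. Bob holds $R_i$ if $i<j$, and Alice holds it if $i>j$. They place their own inputs in coordinate $j$, run $\Pi$, and negate its output.

The registers $R_i$ are never touched, so the other coordinates behave as classical samples from $\mu_0$. These are never $(1,1)$. Hence $\Pi_j$ computes $\AND$ with error at most $1/3$ on every input.

When the input of $\Pi_j$ is drawn from $\mu_0$, the global state at every stage is that of $\Pi$ under $\mu_0^m$. Consider a message $C$ whose receiver holds $S$ in $\Pi$. In $\Pi_j$ this message contributes $\frac12I(R_j;C\mid SR_1\cdots R_{j-1})$ if the receiver is Bob, and $\frac12I(R_j;C\mid SR_{j+1}\cdots R_m)$ if the receiver is Alice. In both cases the chain rule shows that the sum over $j$ is $\frac12I(R;C\mid S)$. Therefore
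\[
\QIC(\Pi,\mu_0^m)=\sum_{j=1}^m\QIC(\Pi_j,\mu_0)=\Omega(m/r).\qedhere
\]
\end{proof}

\end{document}
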